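\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\h}{\underline{H}}
\newcommand{\ph}{{}^p\underline{H}}
\newcommand{\pb}{{}^pb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Cells of parity sheaves on flag varieties}
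\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The characters of the indecomposable parity sheaves on a complex flag variety form the $p$-canonical basis of the Hecke algebra, which divides the Weyl group into $p$-cells. We prove that the left, right and two-sided $p$-cells are the Kazhdan-Lusztig cells whenever $p$ does not divide the order of the Weyl group, and hence for all $p$ above the Coxeter number. In this range the two bases themselves may differ. The proof is uniform in the type: positivity bounds a $p$-cell from above, and a categorical form of Maschke's theorem bounds it from below.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group with Borel subgroup $B$, Weyl group $W$ and Coxeter number $h$, and let $p$ be a prime. The Hecke algebra of $W$ has a Kazhdan-Lusztig basis $\{\h_w\}$. It also has a \emph{$p$-canonical basis} $\{\ph_w\}$, given by the characters of the indecomposable parity sheaves on $G/B$ with coefficients in a field of characteristic $p$ \cite{JMW,JW}.

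One has $\ph_w=\h_w$ exactly when the integral intersection cohomology complex of the Schubert variety of $w$ has no $p$-torsion in its stalks and costalks \cite[\S3]{WB}. Such torsion is abundant. It occurs for primes which are exponentially large in the rank \cite{Wi}, and for fixed $p$ it occurs for almost all $w$ as the rank grows \cite{BT}. It can even occur between two elements of a single right cell \cite{LM}.

The Kazhdan-Lusztig basis partitions $W$ into left, right and two-sided cells \cite{KL}. The same definitions applied to the $p$-canonical basis give the \emph{$p$-cells}, whose study was begun by Jensen \cite{Je}. He proved that in type $A$ they are the Kazhdan-Lusztig cells for every $p$. He also found that this fails for $p=2$ in types $C_2$ and $C_3$; in $C_3$ the Kazhdan-Lusztig cells are not even unions of $p$-cells (see also \cite[\S5]{AHR}). Outside type $A$, the results known to us concern small ranks or particular cells, such as the subregular and submaximal cells treated in \cite{MRT}. In particular it has been open whether the torsion found for $p>h$ can change the cells. We show that it cannot.

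\begin{thm}\label{thm:main}
Suppose that $p$ does not divide $|W|$. Then the left, right and two-sided $p$-cells of $W$ coincide with the left, right and two-sided Kazhdan-Lusztig cells. The two $\Q W$-modules which the two bases attach to a left cell are isomorphic.
\end{thm}

The hypothesis holds for $p>h$, because $|W|$ is the product of the degrees of $W$. The theorem restricts the $p$-canonical basis in terms of the $W$-graph. Write $\le_{LR}$ for the two-sided Kazhdan-Lusztig preorder, in which the longest element is at the bottom.

\begin{cor}\label{cor:main}
Suppose that $p$ does not divide $|W|$, and that $\h_x$ occurs in $\ph_w$.
\begin{enumerate}
\item The two-sided cell of $x$ is not strictly above that of $w$.
\item If the two-sided cell of $w$ contains some $y$ with $\ph_y=\h_y$, then $x\le_{LR}w$.
\end{enumerate}
\end{cor}

In (2) one may take for $y$ the longest element of a parabolic subgroup, or an element which is separated in the sense of \cite{WB}.

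Our argument resembles the method of Williamson in \cite{WB}. There the positivity of the characters of parity sheaves, together with multiplication on both sides, traps $\ph_w$ between two bounds, and one looks for the $w$ at which the bounds meet. For single elements they often do not. We use the same positivity, and bound a whole cell at a time. Positivity and two-sided multiplication show that a minimal $p$-cell spans a submodule of a Kazhdan-Lusztig cell module. This is the upper bound. For the lower bound we give each irreducible representation of $W$ a positive weight, so that every Kazhdan-Lusztig left cell has total weight $1$, and we prove that every left $p$-cell inside it has weight at least $1$. These two bounds always meet. As in Braden's appendix to \cite{WB}, the critical point is that a certain morphism splits once a scalar is non-zero modulo $p$. Here that scalar is a categorical dimension, and Maschke's theorem for $W$ shows that it does not vanish.

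We do not treat the good primes which divide $|W|$, and we do not claim that the two bases give the same partial order on the set of cells.

Section \ref{sec:hecke} recalls cells and proves the upper bound. Section \ref{sec:parity} describes the categories that we use. Section \ref{sec:minimal} analyses a minimal cell and proves the splitting statement. In Section \ref{sec:weights} we obtain the lower bound and deduce Theorem \ref{thm:main} and Corollary \ref{cor:main}. Section \ref{sec:examples} contains examples.

\subsection{Sources}
Several ingredients are adapted from earlier work, and we include proofs of the versions needed. The use of Perron-Frobenius theory for cells follows \cite{KM}. Lemma \ref{lem:proj} and the idea of its proof come from \cite{KMMZ}, and Lemma \ref{lem:duflo} is a form of the theory of Duflo involutions in \cite{MM}. The trace of Lemma \ref{lem:trace} is a modified trace in the sense of \cite{GKP}. Proposition \ref{prop:maschke} is modelled on the theorem of Lorenz \cite{Lo} and Etingof-Ostrik \cite{EO} that a non-semisimple pivotal finite tensor category has a Cartan matrix which is degenerate over the ground field. In characteristic zero our weights are those given by Lusztig's asymptotic ring \cite{Lu}; they were used to study left cells in \cite{Ge}. The categorical theory in characteristic zero is developed in \cite{MMMTZ}.

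\section{The Hecke algebra and cells}\label{sec:hecke}

We specialise the parameter of the Hecke algebra to $1$, and write $b_w,\pb_w\in\Z W$ for the images of $\h_w,\ph_w$. Let $*$ be the anti-involution of $\Z W$ given by $w\mapsto w^{-1}$. We use the following facts (\cite[\S3]{WB}, \cite[Proposition 4.2]{JW}):
\begin{equation}\label{eq:pos}
\pb_w\in b_w+\sum_{x<w}\Z_{\ge0}\,b_x ,
\end{equation}
and each basis contains $1$, has non-negative structure constants, and is permuted by $*$ via $w\mapsto w^{-1}$. The coefficients are already non-negative before specialising, so no information about cells is lost.

Let $\{c_w\}$ be either basis. Write $x\le_L w$ if $c_x$ occurs in some product $c_yc_w$. Define $\le_R$ and $\le_{LR}$ using the products $c_wc_y$ and $c_yc_wc_z$. By positivity these relations are preorders. Their equivalence classes are the left, right and two-sided cells.

Call $I\subset W$ \emph{closed} if the $c_w$ with $w\in I$ span a two-sided ideal. Fix a closed $I\ne W$ and work in the quotient of $\R W$ by this ideal. It has a basis indexed by $W\setminus I$, and we write $S_{\mathcal X}$ for the span of the basis elements in a subset $\mathcal X$. Let $\cJ$ be a minimal two-sided cell in $W\setminus I$. Then $S_\cJ$ is an ideal. Hence it is stable under $*$ and is a product of matrix algebras $\End(E)$, where $E$ runs over a set of irreducible representations of $W$. Fix an element $a=a^*$ in which every basis element has a strictly positive coefficient.

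\begin{lem}\label{lem:PF}
\begin{enumerate}
\item There are $\lambda>0$, an element $e\in S_\cJ$ with strictly positive coefficients, and a linear form $\delta$ on $S_\cJ$ which is strictly positive on $\cJ$, such that
\[ ae=ea=\lambda e,\qquad \delta(az)=\delta(za)=\lambda\delta(z). \]
An eigenvector of $z\mapsto aza$ on $S_\cJ$ is a multiple of $e$ if it is non-negative or has eigenvalue $\lambda^2$.
\item Each left cell $\cL\subset\cJ$ spans a left ideal, and similarly on the right.
\item The space $\{z\in S_\cJ\mid az=\lambda z\}$ lies in the two-sided ideal generated by $e$. Its dimension is the number of left cells in $\cJ$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $z\mapsto aza$ on $S_\cJ$ has a strictly positive matrix. Let $e$ and $\delta$ be the Perron-Frobenius eigenvectors of this operator and its transpose. Left and right multiplication by $a$ commute with the operator, so they rescale $e$ and $\delta$. The scalars agree, because $e^*=e$ and $\delta(e)\ne0$. The last claim is part of the Perron-Frobenius theorem.

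(2) Suppose that $\mathcal X\subset\cJ$ spans a left ideal, and write $e=e'+e''$ with $e'\in S_{\mathcal X}$ and $e''\in S_{\cJ\setminus\mathcal X}$. The component of $ae''$ in $S_{\mathcal X}$ is $\lambda e'-ae'$. It is non-negative and is killed by $\delta$, so it is zero. Hence $\cJ\setminus\mathcal X$ also spans a left ideal, and distinct left cells in $\cJ$ are incomparable.

(3) On $S_\cL$, left multiplication by $a$ has a strictly positive matrix, and the component of $e$ is a positive eigenvector. So $\lambda$ is a simple eigenvalue there, which gives the dimension. If $a$ has the eigenvalue $\lambda$ on $E$, then $\End(E)$ contains some $z\ne0$ with $az=za=\lambda z$, and $z$ is a multiple of $e$ by (1). Thus there is only one such $E$, and $e\in\End(E)$.
\end{proof}

Call $I$ \emph{admissible} if $\{b_w\}_{w\in I}$ and $\{\pb_w\}_{w\in I}$ span the same two-sided ideal. The following is our upper bound.

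\begin{prop}\label{prop:upper}
Let $I\ne W$ be admissible and let $\cJ$ be a minimal two-sided $p$-cell in $W\setminus I$. There is a minimal two-sided Kazhdan-Lusztig cell $\bc$ in $W\setminus I$ with $S_\cJ\subset S_\bc$. The number of left $p$-cells in $\cJ$ equals the number of left cells in $\bc$.
\end{prop}

Here $S_\cJ$ is spanned by elements $\pb_w$, and $S_\bc$ by elements $b_w$.

\begin{proof}
Take $a=\sum_{w\notin I}\pb_w$, which is strictly positive in both bases by \eqref{eq:pos}. Let $e,\lambda$ be attached to $\cJ$. Then $e$ is non-negative in the Kazhdan-Lusztig basis, and its support in that basis is closed downwards under $\le_{LR}$ because $aea=\lambda^2e$. Choose a minimal cell $\bc$ in this support, and let $e_\bc,\lambda_\bc$ be attached to it.

The product $y=ee_\bc$ lies in $S_\cJ\cap S_\bc$. It is non-negative in the Kazhdan-Lusztig basis, and it is non-zero because $b_xb_x^*\ne0$ for $x\in\bc$. Since $ay=\lambda y$ and $ya=\lambda_\bc y$, Lemma \ref{lem:PF}(1) shows that $y$ is a multiple of $e_\bc$. So $\lambda=\lambda_\bc$ and $e_\bc\in S_\cJ$. By the same lemma $e_\bc$ is a multiple of $e$.

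Thus $e\in S_\bc$. As $e$ is a strictly positive combination of the $\pb_w$ with $w\in\cJ$, each of these lies in $S_\bc$ by \eqref{eq:pos}. The last claim follows from Lemma \ref{lem:PF}(3).
\end{proof}

\section{Parity sheaves}\label{sec:parity}

From now on $p$ does not divide $|W|$. We may assume $W\ne1$, so $p$ is odd. Let $\K=\overline{\Q}_p$, let $\bO$ be its valuation ring, and let $\F=\overline{\mathbb F}_p$ be the residue field.

We use the presentation of the category of $B$-equivariant parity sheaves on $G/B$ by diagrams (\cite{EW}, \cite[Part III]{RW}). It is defined over $\Z_p$, and its graded morphism spaces are free of finite rank over a polynomial ring $R$ with an action of $W$. The indecomposable objects over $\Z_p$ are indexed by $W$ up to shift, and they stay indecomposable over $\F$.

The invariants $R^W$ are central in this category. Allow morphisms of all degrees, and divide by the ideal generated by the invariants of positive degree. Since $R$ is finite over $R^W$, the morphism spaces become finitely generated over $\Z_p$. Extending scalars gives a category $\cC_\bO$ and, after adding summands, categories $\cC_\F$ and $\cC_\K$. Dividing by central elements of positive degree does not alter the indecomposable objects, and forgetting the grading only identifies their shifts \cite{GG}. So for $\kk\in\{\F,\K\}$ we have the following.

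\begin{enumerate}
\item[(C1)] $\cC_\kk$ is a Krull-Schmidt monoidal category with finite dimensional morphism spaces and split Grothendieck ring $\Z W$. The classes of its indecomposable objects are the $\pb_w$ if $\kk=\F$, and the $b_w$ if $\kk=\K$.
\item[(C2)] Rotation of diagrams makes $\cC_\kk$ strictly pivotal. The dual $X\mapsto X^*$ induces $*$ on $\Z W$.
\item[(C3)] Turning diagrams upside down gives a contravariant monoidal involution $\D$ with $\D X\cong X$ for all $X$.
\item[(C4)] Every object of $\cC_\F$ comes from an object of $\cC_\bO$, whose image in $\cC_\K$ has the same class. Morphism spaces commute with these extensions of scalars.
\end{enumerate}

If $I$ is closed for the relevant basis, let $\cC_\kk/I$ be the quotient by the morphisms which factor through sums of objects indexed by $I$. It inherits (C1)--(C3), with $\Z W$ replaced by its quotient.

\section{Minimal cells}\label{sec:minimal}

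Fix $\kk\in\{\F,\K\}$, a closed set $I$, and a minimal two-sided cell $\cJ$ in $W\setminus I$. Put $\cC=\cC_\kk/I$ and $S=S_\cJ$. We write $XY$ for $X\otimes Y$, and use the same symbol for an object and its class. Let $\cD$ be the full subcategory of sums of objects in $\cJ$. It is stable under $*$, $\D$ and tensoring on either side. Note that every $X$ is a summand of $XX^*X$. Let $\langle\,,\rangle$ be the inner product on $S$ for which $\cJ$ is orthonormal.

\subsection{Modules}
A \emph{module} is a linear contravariant functor from $\cD$ to finite dimensional vector spaces. Put $h_X=\Hom(-,X)$, and for $X\in\cJ$ let $L_X$ be its simple quotient. The class of a module $M$ in the Grothendieck group is determined by the linear form $Z\mapsto\dim M(Z)$. For $X,Y\in\cC$ define
\[ (X\cdot M\cdot Y)(Z)=M(X^*ZY^*). \]
These operations are exact in $M$ and functorial in $X$ and $Y$. The functor $X\cdot(-)$ is left and right adjoint to $X^*\cdot(-)$, and likewise on the right. We have $X\cdot h_Z\cdot Y\cong h_{XZY}$.

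Let $U$ be the restriction of $\Hom(-,\one)$ to $\cD$, so that $X\cdot U\cong h_X\cong U\cdot X$ for $X\in\cD$. Let $u$ be the largest semisimple quotient of $U$. Choose a minimal projective presentation $h_{\Delta'}\to h_\Delta\to U\to0$. It comes from morphisms $\Delta'\to\Delta\to\one$, and $\dim u(Z)=\langle Z,\Delta\rangle$.

There are two symmetries. Let $M^\vee(Z)$ be the dual vector space of $M(\D Z)$. This is an exact duality which fixes the simple modules, and $(X\cdot M\cdot Y)^\vee\cong X\cdot M^\vee\cdot Y$. Let $M^\dagger(Z)=M(\D(Z^*))$. This is an equivalence with
\[ L_X^\dagger\cong L_{X^*},\qquad U^\dagger\cong U,\qquad (X\cdot M\cdot Y)^\dagger\cong Y^*\cdot M^\dagger\cdot X^*. \]
In particular $u^\dagger\cong u$ and $\Delta^*\cong\Delta$.

Let $N^l$ be the ideal of morphisms $f$ in $\cD$ such that $\id_X\otimes f$ lies in the radical for all $X\in\cC$. Define $N^r$ using $f\otimes\id_Y$, and $N$ using $\id_X\otimes f\otimes\id_Y$. These are the largest ideals inside the radical which are stable under tensoring on the left, on the right, and on both sides. They are preserved by $\D$, and $*$ exchanges $N^l$ and $N^r$. Put $\cD^l=\cD/N^l$, $\cD^r=\cD/N^r$ and $\overline\cD=\cD/N$. By Lemma \ref{lem:PF}(2), there are no non-zero morphisms in $\cD^l$ between objects of different left cells.

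For an ideal $\mathfrak a$, let $M/M\mathfrak a$ be the largest quotient of $M$ killed by $\mathfrak a$. We set
\[ P_X=h_X/h_XN^l,\quad Q_X=h_X/h_XN^r,\quad F_X=h_X/h_XN,\quad \Pi_X=h_X/h_X(N^l+N^r). \]
These are the projective modules over the corresponding quotients of $\cD$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $\mathfrak a$ is stable under tensoring on the left, then $M\mapsto M/M\mathfrak a$ commutes naturally with $X\cdot(-)$. The same holds on the right.
\item For every module $M$, the sequence $\Delta'\cdot M\to\Delta\cdot M\to M\to0$ is exact. For $Z\in\cD$, the morphism $Z\Delta\to Z$ is a split epimorphism.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $X\cdot(-)$ and its adjoint both preserve the modules killed by $\mathfrak a$. For (2), applying $(-)\cdot Z$ to the presentation of $U$ gives the claim for $M=h_Z$, and the general case follows by taking cokernels. Applying $Z\cdot(-)$ instead shows that $h_{Z\Delta}\to h_Z$ is surjective.
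\end{proof}

\begin{lem}\label{lem:proj}
Let $X,Y\in\cD$. If $M$ is a $\cD^l$-module, then $X\cdot M$ is a projective $\cD^l$-module, and similarly on the right. If $M$ is a $\overline\cD$-module, then $X\cdot M\cdot Y$ is a projective $\overline\cD$-module.
\end{lem}

\begin{proof}
Let $A$ be the sum of the indecomposable objects of $\cC$, and apply Lemma \ref{lem:PF} to its class $a$. For a $\cD^l$-module $M'$ with projective cover $P_Z$, put $s(M')=\delta(Z)$. As $P_{AZ}$ surjects onto $A\cdot M'$, we have $s(A\cdot M')\le\lambda s(M')$.

Suppose that equality holds, and let $f:Z'\to Z$ give a minimal presentation of $M'$. Then $P_{AZ}\to A\cdot M'$ is a projective cover, so $\id_A\otimes f$ lies in the radical. Hence $f\in N^l$, and $M'$ is projective.

Now let $\sigma$ be the linear form on $S$ with $\sigma(X)=s(X\cdot M)$ for $X\in\cJ$. We have $\sigma(aX)\le\lambda\sigma(X)$ for each $X\in\cJ$, and $\sigma(ae)=\lambda\sigma(e)$. The coefficients of $e$ are strictly positive, so equality holds for every $X$. This proves the first claim.

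For the second, define $s$ using projective covers over $\overline\cD$. Then $s(A\cdot M'\cdot A)\le\lambda^2s(M')$, and equality again forces $M'$ to be projective. Apply this to the bilinear form $\sigma(X,Y)=s(X\cdot M\cdot Y)$, using $\sigma(ae,ea)=\lambda^2\sigma(e,e)$.
\end{proof}

\begin{lem}\label{lem:duflo}
We have $\Delta\cong\bigoplus_\cL D_\cL$, where $\cL$ runs over the left cells in $\cJ$ and $D_\cL\in\cL$. There are natural isomorphisms $X\cdot u\cong P_X$ and $u\cdot X\cong Q_X$. For $X\in\cJ$, the modules $P_X$ and $Q_X$ are the injective hulls of $L_X$ over $\cD^l$ and $\cD^r$.
\end{lem}

\begin{proof}
Put $\overline U=U/UN^l$, so that $X\cdot\overline U\cong P_X$ by Lemma \ref{lem:basic}. We have $\overline U=\bigoplus_\cL\overline U_\cL$, with $\overline U_\cL$ supported on $\cL$. The module $X\cdot\overline U_\cL$ is again supported on $\cL$. So for $X\in\cJ$ it is $P_X$ if $X\in\cL$, and zero otherwise.

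Let $L_Z$ be a composition factor of $\overline U_\cL$. Then $Z^*\cdot L_Z\ne0$, as one sees by evaluating at $Z^*Z$. Hence $Z^*\in\cL$. For any $X\in\cL$ the object $Z^*$ is a summand of some $YX$, so $X\cdot L_Z\ne0$. By Lemma \ref{lem:proj}, the indecomposable module $P_X$ is the direct sum of the modules $X\cdot L_Z$ over all composition factors of $\overline U_\cL$. So there is exactly one factor.

Thus $\overline U$ is semisimple and equals $u$. This proves the claims about $\Delta$ and $X\cdot u$, and the same argument applies on the right. Finally $P_X$ and $Q_X$ are self-dual under $\vee$, because $u$ is.
\end{proof}

\begin{lem}\label{lem:trace}
There are linear forms $t$ on the endomorphism rings of the projective $\cD^l$-modules such that $t(gf)=t(fg)$, and such that $(g,f)\mapsto t(gf)$ is a perfect pairing between $\Hom(P',P)$ and $\Hom(P,P')$.
\end{lem}

\begin{proof}
Fix a projective cover $\pi:P_\Delta\to u$ and an injective hull $\iota:u\to P_\Delta$. Let $P$ be a projective $\cD^l$-module, and let $\alpha:P\to u$ and $\gamma:u\to P$. Choose $\tilde\alpha:P\to P_\Delta$ with $\pi\tilde\alpha=\alpha$. Then $\tilde\alpha\gamma=\iota\xi$ for a unique $\xi\in\End(u)=\prod_\cL\kk$. Let $\beta(\alpha,\gamma)$ be the sum of the entries of $\xi$.

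Two choices of $\tilde\alpha$ differ by a morphism in the radical. Such a morphism between injective modules kills the socle, so $\beta$ is well defined. Clearly $\beta(\alpha g,\gamma)=\beta(\alpha,g\gamma)$. The pairing $\beta$ is perfect, as one checks for indecomposable $P$.

Let $\eta_X:\one\to X^*X$ and $\epsilon_X:X^*X\to\one$ be the pivotal structure maps. We let morphisms of $\cC$ act on $u$ without changing notation. For $f\in\End(X)$ put
\[ t(f)=\beta\bigl(\epsilon_X,(\id\otimes f)\eta_X\bigr), \]
computed on the projective module $X^*X\cdot u$. This depends only on the image of $f$ in $\End(P_X)$. For $f:X\to Y$ and $g:Y\to X$ we have
\begin{align*}
t(gf)&=\beta\bigl(\epsilon_X(\id\otimes g),(\id\otimes f)\eta_X\bigr)\\
&=\beta\bigl(\epsilon_Y(g^*\otimes\id),(f^*\otimes\id)\eta_Y\bigr)=t(fg).
\end{align*}
The two arguments of $\beta$ in the first line are the images of $g$ and $f$ under the adjunction isomorphisms
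\[ \Hom(P_Y,P_X)\cong\Hom(X^*Y\cdot u,u),\qquad \Hom(P_X,P_Y)\cong\Hom(u,X^*Y\cdot u). \]
So the pairing is perfect.
\end{proof}

\subsection{The splitting}
Let $\cA$ be the abelian category of modules killed by both $N^l$ and $N^r$. It contains all simple modules, and $\Pi_X$ is the projective cover of $L_X$ in $\cA$. Every map $P_X\to Q_Y$ factors through $\Pi_X$, and $Q_Y$ is injective over $\cD^r$. So for $X,Y\in\cJ$ we have
\begin{equation}\label{eq:K}
\dim\Hom(P_X,Q_Y)=\dim\Pi_X(Y).
\end{equation}

A $\cD^l$-module $M$ lies in $\cA$ if and only if $f\cdot M=0$ for all $f\in N^l$. Indeed, the latter condition says that $M$ kills $g\otimes\id_Z$ for all $g\in N^r$ and $Z\in\cD$. These morphisms lie in $N^r$, and $g$ factors through $g\otimes\id_\Delta$ by Lemma \ref{lem:basic}(2).

Consequently each $V\in\cA$ defines a functor $P_X\mapsto X\cdot V$ from projective $\cD^l$-modules to projective $\cD^l$-modules. Extend it to a right exact functor $M\mapsto M\star V$ on all $\cD^l$-modules. There are isomorphisms
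\begin{equation}\label{eq:star}
(X\cdot M)\star V\cong X\cdot(M\star V),\qquad u\star V\cong V.
\end{equation}
The first is natural in $X$ and $M$; it is clear for projective $M$ and extends by right exactness. The second follows from Lemma \ref{lem:basic}(2). By \eqref{eq:star} and the criterion above, $M\star V\in\cA$ whenever $M\in\cA$.

\begin{prop}\label{prop:maschke}
If $D$ is an indecomposable summand of $\Delta$, then $\Pi_D=L_D$.
\end{prop}

\begin{proof}
\emph{Step 1: after tensoring the Grothendieck group with $\kk$, the class of $u$ lies in the span of the classes of the $\Pi_Y$.}

The algebra $\kk W$ is semisimple, since the characteristic of $\kk$ does not divide $|W|$. The $\kk$-span of $\cJ$ is an ideal in a quotient of it, and so has a unit element. This element is fixed by $*$ and acts as the identity on the class of $u$. As $X\cdot u\cong P_X$, the class of $u$ is a $\kk$-linear combination of the classes of the $P_X$.

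It remains to express these in terms of the $\Pi_Y$. For $X,Z\in\cJ$ we have $F_{XZ}\cong X\cdot(U/UN)\cdot Z$. By Lemma \ref{lem:proj} this is the direct sum of the modules $X\cdot L\cdot Z$, where $L$ runs over the composition factors of $U/UN$. Applying $\Hom(-,u)$ gives
\[ \dim P_{X^*}(Z)=\dim u(XZ)=\sum_L\dim\Hom(X\cdot L,Q_{Z^*}). \]
Each $X\cdot L$ is a sum of modules $P_Y$. By \eqref{eq:K} and the symmetry $\dagger$, we have $\dim\Hom(P_Y,Q_{Z^*})=\dim\Pi_{Y^*}(Z)$. So the class of $P_{X^*}$ is a sum of classes of modules $\Pi_{Y^*}$.

\emph{Step 2: a dimension function.}
Let $\nu$ be a non-zero composite $P_D\to L_D\to P_D$. It annihilates the radical of $\End(P_D)$, so $t(\nu)\ne0$ by Lemma \ref{lem:trace}. For $V\in\cA$ put $d(V)=t(\nu\star V)$, the trace of an endomorphism of $D\cdot V$.

A short exact sequence in $\cA$ gives, on applying $D\cdot(-)$, a split exact sequence of projective $\cD^l$-modules compatible with $\nu$. As $t$ is a trace, $d$ is additive. Since $d(u)=t(\nu)\ne0$, Step 1 provides a projective object $\Pi$ of $\cA$ with $d(\Pi)\ne0$.

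\emph{Step 3: averaging.}
Let $P,P'$ be projective $\cD^l$-modules and let $g:P\star\Pi\to P'\star\Pi$. By Lemma \ref{lem:trace} there is a unique $\Tr(g):P\to P'$ such that
\[ t\bigl(f\circ\Tr(g)\bigr)=t\bigl((f\star\Pi)\circ g\bigr)\qquad\text{for all }f:P'\to P. \]
Because $t$ is a trace, we have
\begin{equation}\label{eq:Tr}
\Tr\bigl((f_1\star\Pi)\,g\,(f_2\star\Pi)\bigr)=f_1\Tr(g)f_2 .
\end{equation}
Put $\theta=\Tr(\id_{P_D\star\Pi})\in\End(P_D)$. Then $t(\nu\theta)=d(\Pi)\ne0$. So $\theta$ is not in the radical, and is therefore invertible.

Let $q:\Pi_D\to L_D$ be the projection. Then $q\star\Pi$ is a surjection in $\cA$. Its target is a summand of $u\star\Pi\cong\Pi$, so it has a section $s$. Using \eqref{eq:star}, define
\[ r_X=\Tr(X\cdot s):X\cdot L_D\to X\cdot\Pi_D\qquad(X\in\cD). \]
By \eqref{eq:Tr} these maps are natural in $X$. So by Lemma \ref{lem:basic}(2), $r_{\Delta'}$ and $r_\Delta$ induce a map $r:L_D\to\Pi_D$.

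We have $\Delta\cdot L_D\cong P_D$ by the proof of Lemma \ref{lem:duflo}, and $(\Delta\cdot q)r_\Delta=\theta$ by \eqref{eq:Tr}. Hence $qr$ is induced by an automorphism of $P_D$, and is non-zero. Thus $q$ splits, and $\Pi_D=L_D$.
\end{proof}

\begin{cor}\label{cor:split}
For $X,Y\in\cJ$ we have $\Delta\cdot u\cdot Y\cong F_Y$ and $\Delta\cdot L_X\cong P_X$, and $\dim\Hom(P_X,Q_Y)=\langle X,Y\rangle$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:maschke} and \eqref{eq:K}, the spaces $\Hom(P_\Delta,Q)$ and $\Hom(u,Q)$ have the same dimension for every projective $\cD^r$-module $Q$. Taking $Q=L_X\cdot Y^*$ gives
\[ \dim\Hom(\Delta\cdot u\cdot Y,L_X)=\dim\Hom(u\cdot Y,L_X)=\langle X,Y\rangle. \]
As $\Delta\cdot u\cdot Y$ is projective over $\overline\cD$, it is $F_Y$. In particular $F_Y$ is self-dual, so its socle is $L_Y$. Therefore
\[ \dim\Hom(\Delta\cdot L_X,Q_Y)=\dim\Hom(L_X,F_Y)=\langle X,Y\rangle. \]
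Now $\Delta\cdot L_X$ is a sum of modules $P_Z$, and $\Hom(P_Z,Q_Z)\ne0$ for every $Z\in\cJ$. This forces $\Delta\cdot L_X\cong P_X$, and the last claim follows.
\end{proof}

\section{Weights}\label{sec:weights}

We keep the notation of Section \ref{sec:minimal} and define a linear form on $S$ by
\[ \psi(z)=\langle\Delta z,\Delta\rangle. \]
For a left cell $\cL\subset\cJ$, let $\varepsilon_\cL$ be the component in $S_\cL$ of the unit of $S$. By Lemma \ref{lem:PF}(2), right multiplication by $\varepsilon_\cL$ is the projection of $S$ onto $S_\cL$. In particular $\Delta\varepsilon_\cL=D_\cL$.

\begin{lem}\label{lem:weights}
\begin{enumerate}
\item For $X,Y\in\cD$ we have $\dim\Hom_{\overline\cD}(X,Y)=\psi(XY^*)=\psi(Y^*X)$.
\item We have $\psi=\sum_E\omega_E\chi_E$ with all $\omega_E>0$. Here $E$ runs over the simple $S$-modules, and $\chi_E$ is the character of $E$.
\item For a left cell $\cL\subset\cJ$ we have $\sum_E\omega_E[S_\cL:E]=1$.
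\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $V=U/UN$. Then $F_Y\cong V\cdot Y\cong Y\cdot V$, so $\dim F_Y(X)=\dim V(XY^*)=\dim V(Y^*X)$. By Corollary \ref{cor:split}, $\dim F_Y(X)=\psi(XY^*)$. The products $XY^*$ span $S$, so $\dim V(-)=\psi$.

(2) By (1), $\psi$ is a trace, so it is a combination of the $\chi_E$. For $Z\in\cJ$, let $\rho_Z$ be the operator on $S$ which sends $X\in\cJ$ to the class $X'$ determined by $X\cdot L_Z\cong P_{X'}$. It commutes with left multiplication, and $\rho_Z\Delta=Z$ by Corollary \ref{cor:split}. So the $\rho_Z$ are linearly independent. They therefore span the algebra of right multiplications, which has dimension $|\cJ|$. By the same corollary,
\[ \langle\rho_ZX,Y\rangle=\dim\Hom(X\cdot L_Z,Q_Y)=\dim\Hom(L_Z,X^*\cdot u\cdot Y). \]
Applying $\dagger$ shows that this equals $\langle\rho_{Z^*}Y,X\rangle$. So the algebra of right multiplications is closed under transposition.

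Transposition permutes the primitive central idempotents $1_E$ of this algebra. It fixes each of them, because a non-zero real matrix has non-zero product with its transpose. Hence
\[ \omega_E\dim E=\psi(1_E)=\langle\Delta1_E,\Delta1_E\rangle. \]
Finally $\Delta1_E\ne0$, because $\rho_Z(\Delta1_E)=Z1_E$ for all $Z\in\cJ$.

(3) The sum equals $\psi(\varepsilon_\cL)=\langle D_\cL,\Delta\rangle=1$.
\end{proof}

Now let $I$, $\cJ$ and $\bc$ be as in Proposition \ref{prop:upper}. We apply the above twice: to $\cJ$ in $\cC_\F/I$, keeping the same notation, and to $\bc$ in $\cC_\K/I$, where we write $\overline\cD{}^0$, $\psi^0$ and $\omega^0_E$. Define the \emph{weight} of an $S_\bc$-module $M$ to be
\[ \wt(M)=\sum_E\omega_E^0[M:E]. \]
It is additive, and is positive on non-zero modules. Every Kazhdan-Lusztig left cell in $\bc$ has weight $1$. The following is our lower bound.

\begin{prop}\label{prop:lower}
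For every left $p$-cell $\cL\subset\cJ$ we have $\wt(S_\cL)\ge1$.
\end{prop}

\begin{proof}
Let $X,Y$ be objects of $\cC_\bO$ which are sums of objects indexed by $\cJ\cup I$. By Proposition \ref{prop:upper}, their images in $\cC_\K/I$ are sums of objects in $\bc$. Consider the map
\[ \Hom_{\cC_\bO}(X,Y)\to\Hom_{\overline\cD{}^0}(X,Y). \]
Its image is a finitely generated $\bO$-module which spans the target. As $\bO$ is a valuation ring, the image is free of rank $\psi^0(Y^*X)$.

The kernels of these maps form an ideal which is stable under tensoring on both sides. It contains the identities of the objects indexed by $I$, because $I$ is admissible. By (C4) it reduces to an ideal $N'$ of $\cD$, stable on both sides, with
\begin{equation}\label{eq:flat}
\dim\Hom_{\cD/N'}(X,Y)=\psi^0(Y^*X).
\end{equation}
For $X=Y\in\cJ$ this is non-zero. So $N'$ contains no identity of a non-zero object, and hence $N'\subset N$.

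The ideals $N_i=N^i+N'$ are stable on both sides. Here $N^i$ is the $i$-th power of $N$, so $N_0$ consists of all morphisms, $N_1=N$, and $N_i=N'$ for large $i$. Put $\Lambda_i(Y)=h_YN_i/h_YN_{i+1}$. This is a $\overline\cD$-module, and Lemma \ref{lem:basic}(1) gives
\[ X\cdot\Lambda_i(Y)\cdot Z\cong\Lambda_i(XYZ). \]
Since $Y$ is a summand of $YY^*Y$, Lemma \ref{lem:proj} shows that $\Lambda_i(Y)$ is projective over $\overline\cD$. Define $\Lambda(Y)\in S$ by $\bigoplus_i\Lambda_i(Y)\cong F_{\Lambda(Y)}$.

The operator $\Lambda$ on $S$ commutes with left and right multiplication, so it is multiplication by a central element $\zeta\in S$. As $\Lambda_0(Y)=F_Y$, the matrix of $\Lambda-\id$ in the basis $\cJ$ is non-negative. The same is true with $\zeta^*$ in place of $\zeta$, because $*$ permutes $\cJ$.

By \eqref{eq:flat} and Lemma \ref{lem:weights}(1) we have $\psi^0(Y^*X)=\psi((\zeta Y)^*X)$. Hence $\psi^0(z)=\psi(\zeta^*z)$ for all $z\in S$, and
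\[ \wt(S_\cL)=\psi^0(\varepsilon_\cL)=\langle\Delta\zeta^*\varepsilon_\cL,\Delta\rangle=\langle\zeta^*D_\cL,\Delta\rangle\ge\langle D_\cL,\Delta\rangle=1. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The empty set is admissible. Let $I\ne W$ be admissible, and take $\cJ$ and $\bc$ as in Proposition \ref{prop:upper}. Both contain the same number $m$ of left cells, and $S_\cJ\subset S_\bc$. Now $\wt(S_\bc)=m$, while $\wt(S_\cJ)\ge m$ by Proposition \ref{prop:lower}. Therefore $S_\cJ=S_\bc$, and every left $p$-cell in $\cJ$ has weight exactly $1$.

By \eqref{eq:pos} we have $\cJ\subset\bc$ as subsets of $W$. They have the same size, so they are equal. Thus $I\cup\bc$ is admissible, and induction proves the claim about two-sided cells.

It remains to compare the left cells inside $\bc=\cJ$. Let $\Gamma_1,\dots,\Gamma_m$ be the Kazhdan-Lusztig left cells. Choose $w_i\in\Gamma_i$ of minimal length, and number the cells so that these lengths are weakly increasing. Let $\cL_i$ be the left $p$-cell containing $w_i$.

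By \eqref{eq:pos}, the element $\pb_{w_i}$ has a non-zero component in $S_{\Gamma_i}$ and lies in the left ideal $S_{\Gamma_1}\oplus\dots\oplus S_{\Gamma_i}$. For $w\in\cL_i$, the element $\pb_w$ occurs in a product $\pb_y\,\pb_{w_i}$, so by positivity it lies in the same left ideal. It follows that the $\cL_i$ are distinct, and that
\[ S_{\cL_1}\oplus\dots\oplus S_{\cL_i}\subset S_{\Gamma_1}\oplus\dots\oplus S_{\Gamma_i}. \]
Both sides have weight $i$, so they are equal. As before, \eqref{eq:pos} and a count of dimensions give $\cL_1\cup\dots\cup\cL_i=\Gamma_1\cup\dots\cup\Gamma_i$ for all $i$. Hence $\cL_i=\Gamma_i$. Passing to successive quotients gives $S_{\cL_i}\cong S_{\Gamma_i}$. These modules are defined over $\Q$, so they are isomorphic over $\Q$. The claim for right cells follows by applying $*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) The proof above constructs a chain of admissible sets, each obtained from the previous one by adding a two-sided cell. Suppose that $I\cup\bc$ is the first to contain $w$. Then $x\in I\cup\bc$. If the cell of $x$ were strictly above $\bc$, then $x\in I$. Since $I$ is closed, this would give $w\in I$, a contradiction.

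(2) By Theorem \ref{thm:main}, $w$ and $y$ lie in the same two-sided $p$-cell. So $\pb_w$ occurs in some product $\pb_z\,b_y\,\pb_{z'}$. By positivity $b_x$ occurs in this product too, and therefore $x\le_{LR}y$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The primes covered}
In types $B_n$, $C_n$ and $D_n$, Theorem \ref{thm:main} applies to all $p>n$. It applies to $p\ge5$ in types $G_2$ and $F_4$, to $p\ge7$ in type $E_6$, and to $p\ge11$ in types $E_7$ and $E_8$. For $G_2$ and $F_4$ these are all the good primes.

\subsection{Type $B_2$ with $p=2$}
This example shows how the lower bound can fail when $p$ divides $|W|$. For a suitable labelling $s,t$ of the simple reflections, the only element at which the two bases differ is ${}^2b_{tst}=b_{tst}+b_t$ \cite[\S5]{WB}.

Let $I$ consist of the longest element. The minimal Kazhdan-Lusztig cell $\bc$ in $W\setminus I$ has left cells $\{s,ts,sts\}$ and $\{t,st,tst\}$. Each affords the sum of the reflection representation and a one-dimensional representation, and the three representations involved all have weight $1/2$. Modulo $I$ we have
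\[ b_t\,b_{st}={}^2b_{tst},\qquad b_s\,{}^2b_{tst}=2b_{st}. \]
Thus $\{st,tst\}$ is a left $2$-cell, and $\cJ=\bc\setminus\{t\}$ is a minimal two-sided $2$-cell. Proposition \ref{prop:upper} still holds. However, $\{st,tst\}$ affords only the reflection representation, so it has weight $1/2$.

\subsection{The remaining good primes}
Apart from the assumption that $p$ is odd, we used the hypothesis on $p$ only in Step 1 of the proof of Proposition \ref{prop:maschke}, to know that the $\F$-span of $\cJ$ has a unit. This can fail at good primes dividing $|W|$, as it does for the cell of the longest element. Our argument does not decide whether Theorem \ref{thm:main} extends to these primes.

\end{document}
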